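\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathsf U}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Absolute continuity without separation]{Absolute continuity of Furstenberg measures on flag varieties without separation}
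\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Furstenberg measure of a finitely supported, Zariski dense random walk on $\SL_d(\R)$ is absolutely continuous as soon as the random walk entropy exceeds the rate of volume contraction on the flag variety. The threshold is sharp, and no separation, algebraicity or spectral gap is assumed. More generally, the measure is absolutely continuous unless it is the Poisson boundary of the walk. The proof sums information from many blocks of the walk and turns it into smoothing by averaging over conjugates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two basic questions about a stationary measure are what its dimension is and whether it has a density. The expected answers compare the entropy of the random walk with its rate of contraction, and the common difficulty is that distinct products can be extremely close to each other. For the dimension of self-similar measures, Hochman \cite{Hoc14} overcame this under exponential separation, Kittle and Kogler \cite{KK25} weakened that hypothesis by variance summation, and on the line it has now been removed \cite{OAI26}, \cite{KK26}. This paper removes separation from the second question for random walks on $\SL_d(\R)$, for every $d$ and at the optimal threshold.

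Let $d\ge2$, let $G=\SL_d(\R)$ and let $\F$ be the variety of full flags in $\R^d$, with its rotation invariant probability measure $\vol$. Throughout, $\mu$ is a finitely supported probability measure on $G$ whose support generates a Zariski dense subgroup $\Gamma$. Let $\gamma_1,\gamma_2,\dots$ be independent samples of $\mu$ and put $q_n=\gamma_1\cdots\gamma_n$. The Lyapunov exponents of $\mu$ satisfy $\chi_1>\dots>\chi_d$, and there is a unique probability measure $\nu$ on $\F$ with $\mu*\nu=\nu$, called the \textbf{Furstenberg measure} (see \cite{BQ16}). Write
\[
h_\mu=\lim_{n\to\infty}\frac1nH(q_n)\qquad\text{and}\qquad J_\mu=\sum_{i<j}(\chi_i-\chi_j)
\]
for the random walk entropy and the rate at which the walk contracts volume on $\F$. It is well known that $\nu$ is singular if $h_\mu<J_\mu$ (cf. \cite{Led85}, \cite{KLP11}). Our main result covers the whole opposite range.

\begin{theorem}[Absolute continuity above the entropy threshold]\label{main}
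If $h_\mu>J_\mu$, then $\nu$ is absolutely continuous. Its density $\rho$ satisfies $\int\rho\log^A(1+\rho)\,d\vol<\infty$ for every $A>0$.
\end{theorem}

The stationary measures on projective space and on the Grassmannians are images of $\nu$, so they are then absolutely continuous as well. If the atoms of $\mu$ freely generate a semigroup, the hypothesis follows from the one-step inequality $H(\mu)>2\sum_{j<d}\E\log\|\wedge^j\gamma_1\|$.

We in fact prove a dichotomy. The Furstenberg entropy is the mutual information $h_F=I(\gamma_1;\gamma_1\xi)$, where $\xi$ is an independent sample of $\nu$. One has $h_F\le h_\mu$, with equality exactly when $(\F,\nu)$ is the Poisson boundary \cite{KV83}.

\begin{theorem}[Dichotomy]\label{dichotomy}
If $(\F,\nu)$ is not the Poisson boundary of $(\Gamma,\mu)$, then the conclusion of Theorem~\ref{main} holds.
\end{theorem}

For dense subgroups this decides the question completely.

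\begin{corollary}\label{classification}
Suppose that $\Gamma$ is dense in $G$ and is generated by $\operatorname{supp}\mu$ as a semigroup. Then $\nu$ is absolutely continuous if and only if $h_\mu>J_\mu$.
\end{corollary}

It is a classical open problem whether all Bernoulli convolutions with parameter close to $1$ are absolutely continuous. The analogue for matrices is true.

\begin{corollary}\label{nearrotations}
For all $d\ge2$ and $p>0$ there is $\eps>0$ such that $\nu$ is absolutely continuous whenever every atom of $\mu$ has mass at least $p$ and norm at most $1+\eps$.
\end{corollary}

Finitely supported $\mu$ with absolutely continuous $\nu$ were first found by B\'ar\'any, Pollicott and Simon \cite{BPS12}, for typical members of a family, and by Bourgain \cite{Bou12}, using algebraic matrices near the identity. Further constructions, also in higher rank, are in \cite{BISG17}, \cite{BQ18} and \cite{Leq22}. The closest general criterion is due to Kittle \cite{Kit25}. It concerns $d=2$, assumes exponential separation, and asks $h_\mu/J_\mu$ to be large in terms of the separation rate. Hochman and Solomyak \cite{HS17} showed for $d=2$ that $h_\mu\ge J_\mu$ and exponential separation give $\dim\nu=1$. In the other direction, $\nu$ is singular for discrete subgroups of $\SL_2(\R)$ by B\'enard \cite{Ben26} and Kosenko and Tiozzo \cite{KT26}. We do not treat the critical case $h_\mu=J_\mu$ beyond Corollary~\ref{classification}, and we do not prove a spectral gap.

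Section~\ref{sec:outline} contains an outline and the notation, and section~\ref{sec:prelim} the preliminaries. We prove an entropy gap at polynomial depth in section~\ref{sec:entropy}, sum information in section~\ref{sec:sum} and derive smoothing estimates in section~\ref{sec:smooth}. The proofs are completed in section~\ref{sec:end}.

\section{Outline and Notation}\label{sec:outline}

\subsection{Outline of proofs}
Let $\rho_n$ be the density of $\mu^{*n}*\vol$. We show that $\|\rho_{n+1}-\rho_n\|_1$ decays faster than any power of $n$. Say that information about $q_n$ lies at \emph{depth} $D$ if it becomes visible at scale $2^{-D}$ in a left-invariant metric. At depth $0$ the product $q_n$ carries about $h_*n$ bits, where $h_*\le\min\{h_F,J_\mu\}$. Under the hypothesis of either theorem, a linear amount of information therefore lies deeper. Without separation we do not know how deep.

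\subsubsection*{\textbf{Entropy at Polynomial Depth}}
We first find a linear amount at depth at most $n^{C}$. By the effective Nullstellensatz, all relations that hold to this precision hold exactly for some tuple of algebraic matrices. Diophantine approximation is used in a similar way in \cite{BV19}. To bound the entropy of the algebraic walk from below, we deduce from Breuillard's height gap \cite{Bre11} a uniform, exponential form of Powers' averaging \cite{Pow75}.

\subsubsection*{\textbf{Information Summation}}
Later steps of the walk expand the differences inside an earlier block, so blocks at different positions deliver their deep information to a common range of depths. This idea comes from variance summation \cite{Kit25}, \cite{KK25} and from \cite{OAI26}, \cite{KK26}. We add up information instead of variance. The letters between the blocks act as a random hash function, which keeps the contributions from cancelling.

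\subsubsection*{\textbf{Smoothing}}
Suppose that two values of a block differ by $x$, at depth about $L$. After the next letters $g$ they differ by $g^{-1}xg$. The law of this conjugate avoids proper subgroups, so the Bourgain--Gamburd method \cite{BG08}, \cite{BISG17} gives it a spectral gap at frequencies up to $2^{KL}$, for any fixed $K$. We use this gain first to make $\rho_n$ nearly bounded. Then, as in Shmerkin's argument for convolutions \cite{Shm14}, we use it to remove the remaining oscillation.

\subsubsection*{\textbf{Independent Trials}}
Either some deep information is summed over so many blocks that smoothing occurs with overwhelming probability, or each of about $\log n$ dyadic scales offers about $K$ independent chances of smoothing. All of these fail with probability at most $n^{-cK}$, and $K$ is arbitrary.

\subsection{Notation}
Logarithms are to base $2$. Constants $C,c,\kappa>0$ and implied constants depend on $\mu$ and on parameters that have been fixed, and may change from line to line. The $\gamma_i$ are called \emph{letters}, and a \emph{block} is a product of consecutive letters. Let $\g=\mathfrak{sl}_d(\R)$ and $\lambda=\chi_1-\chi_d$. If $g\in G$ has singular values $\sigma_1\ge\dots\ge\sigma_d$, put
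\[
|g|=\log\|\Ad g\|=\log(\sigma_1/\sigma_d),\qquad J(g)=\sum_{i<j}\log(\sigma_i/\sigma_j).
\]
We write $\Jac_g$ for the Jacobian of $g$ on $\F$ and $g_*f$ for the density of the image of $f\,d\vol$. For a probability density $f$ let $\Ent(f)=\int f\log f\,d\vol$, and let $e_n=\Ent(\rho_n)\in[0,Cn]$.

Fix a left-invariant Riemannian metric on $G$. Conjugation by $g$ is $2^{|g|}$-Lipschitz. Tile $G$ by the Voronoi cells of a fine net, and subdivide each tile by a shifted dyadic grid in exponential coordinates. This gives nested partitions $\D_D$, for real $D\ge0$, whose cells have diameter $O(2^{-D})$ and such that a ball of radius $2^{-D}$ meets $O(1)$ cells. We write $\D_D(g)$ for the cell containing $g$, and $H_n=H(\D_0(q_n))$.

For finitely valued random variables, $\iota(A|B)$ denotes the random variable $-\log\P(A|B)$, evaluated at the values taken by $A$ and $B$. For a block $w$ and $D\le D'$ put
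\[
\iota_w(D,D')=\iota\big(\D_{D'}(w)\,|\,\D_D(w)\big).
\]
This is at most $Cm$ if $w$ has $m$ letters.

\begin{definition}
A block $w$ is \textbf{$(L,\kappa)$-rich} if $\iota_w(L,2L)\ge\kappa L$.
\end{definition}

Many statements involve a large parameter $t$. It is then understood that all lengths and depths are at most $t^{C}$, and that the parameters $m,n,L$ are at least $t^c$. A quantity is \emph{negligible} if it is $O_A(t^{-A})$ for every $A$, and an event holds \emph{w.o.p.} if its complement has negligible probability. We put $\Theta=\log^{30}t$, and write $X\lesssim Y$ if $X\le Y+O(\log^2t)$ w.o.p. By Markov's inequality,
\begin{equation}\label{info}
\iota(A|B,B')\lesssim\iota(A|B),
\end{equation}
and $\iota(A|B)\lesssim0$ if $A$ takes at most $t^{C}$ values for each value of $B$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Random matrix products}
We use three standard facts, for which see \cite[Chapters 13 and 14]{BQ16}.
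\begin{itemize}
\item[(R1)] For each $\eps>0$, the probability that $\big||q_n|-\lambda n\big|>\eps n$ is exponentially small in $n$.
\item[(R2)] Let $V$ be $\g$ or $\wedge^j\R^d$ with $0<j<d$. For every linear form $\Phi$ of norm one on $\End(V)$ and every $r\ge2^{-n}$, we have $\P(|\Phi(q_n)|\le r\|q_n\|_V)\le Cr^\kappa$. The same holds for $q_n^{-1}$.
\item[(R3)] The Wasserstein distance between $\mu^{*n}*\vol$ and $\nu$ is $O(2^{-\kappa n})$.
\end{itemize}
For (R2), note that these representations are proximal and strongly irreducible. Hence, with exponentially small exceptions and errors, $q_n$ is a rank one operator whose image and kernel are determined by the first and second half of the letters respectively, and both are H\"older regular.

For $\xi\in\F$ let $\xi_j\in\wedge^j\R^d$ be a unit vector representing its $j$-dimensional subspace, and put $\tau(g,\xi)=\max_j\log(\|\wedge^jg\|/\|g\xi_j\|)$. By (R2),
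\begin{equation}\label{transversal}
\P(\tau(q_n,\xi)\ge r)\le C2^{-\kappa r}\qquad\text{for all }\xi\in\F\text{ and }r\le n.
\end{equation}

\begin{lemma}\label{shadow}
Let $r\ge1$ and $\tau(g,\xi)\le r$. Then $\Jac_g(\xi)=2^{-J(g)+O(r)}$. Moreover, the flag $g\xi$ and the integer parts of the $\log\sigma_i(g)$ determine $\D_0(g)$ up to $2^{O(r)}$ choices.
\end{lemma}

\begin{proof}
Let $k'$ and $k$ be rotations taking the standard flag to $\xi$ and $g\xi$. Then $p=k^{-1}gk'$ is upper triangular and $|p_{11}\cdots p_{jj}|=\|g\xi_j\|$, so $|p_{jj}|=2^{O(r)}\sigma_j$. This gives the first claim, since $\Jac_g(\xi)=\prod_{i<j}|p_{jj}/p_{ii}|$. For $l\ge j$ the minor $p_{11}\cdots p_{j-1,j-1}p_{jl}$ is at most $\sigma_1\cdots\sigma_j$ in absolute value, so $|p_{jl}|\le2^r\sigma_j$. With $a=\operatorname{diag}(\sigma_i)$ we get $\|a^{-1}p\|\le C2^r$, and hence $\dist(g,ka)=O(r)$.
\end{proof}

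\subsection{Non-concentration of conjugates}
Let $g=g_1g_2$, where $g_1,g_2$ are consecutive blocks of $n$ letters. We call $g$ \emph{$\eps$-typical} if $\big||g_i|-\lambda n\big|\le\eps n$ for $i=1,2$.

\begin{lemma}\label{conjugates}
Let $X\in\g$ be non-zero with $|X|2^{2(\lambda+\eps)n}$ sufficiently small, and let $\varphi$ be a linear form of norm one on $\g$. Suppose that $S\subset G$ satisfies
\[
|\varphi(\log(u^{-1}u'))|\le r|X|2^{2\lambda n}
\]
for all $u,u'\in S$ near the identity. Then, with $C,\kappa$ depending only on $\mu$,
\[
\P\big(g\text{ is $\eps$-typical and }g^{-1}\exp(X)g\in S\big)\le C(2^{2\eps n}r)^\kappa+C2^{-\kappa n}.
\]
\end{lemma}

\begin{proof}
Let $g_1'$ be an independent copy of $g_1$. By Cauchy--Schwarz, the square of the probability is at most the probability that the event holds for both $g_1g_2$ and $g_1'g_2$. Put $Y=\Ad(g_1^{-1})X$, $Y'=\Ad(g_1'^{-1})X$ and $Z=\log(\exp(-Y)\exp(Y'))$. Then $|Z|\asymp|Y-Y'|$, and on this event
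\begin{equation}\label{small}
|\varphi(\Ad(g_2^{-1})Z)|\le r|X|2^{2\lambda n}.
\end{equation}
Let $y\ge2^{-n}$. Conditioning on $g_1'$ and applying (R2) to a form that vanishes on $Y'$, we get $|Y-Y'|\ge y|X|2^{|g_1|}$ outside probability $Cy^\kappa$. As $Z$ is independent of $g_2$, we likewise get $|\varphi(\Ad(g_2^{-1})Z)|\ge y|Z|2^{|g_2|}$ outside probability $Cy^\kappa$. These bounds contradict \eqref{small} if $y^2\ge C2^{2\eps n}r$.
\end{proof}

\subsection{Entropy of cells and of densities}
If $\xi$ is a random flag independent of $q_n$, then Lemma~\ref{shadow} and \eqref{transversal} with $r=C\log n$ give
\begin{equation}\label{recover}
H(\D_0(q_n)\,|\,q_n\xi)=O(\log n),\qquad\E\log\Jac_{q_n}(\xi)=-\E J(q_n)+O(\log n).
\end{equation}

\begin{lemma}\label{chain}
We have $e_n=\E J(q_n)-H_n+O(\log n)$. Moreover, let $\G$ be a finitely valued function of the first $b\ge2$ letters, and suppose that $q_b=hu$, where $h$ is a function of $\G$ and $\dist(u,1)\le1$. If $\xi$ is an independent flag with density $\rho_s$, then
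\begin{equation}\label{increment}
e_{b+s}\le e_b+\E\,\Ent(u\xi\,|\,\G)+O(\log b),
\end{equation}
where $\Ent(u\xi\,|\,\G)$ refers to the conditional density.
\end{lemma}

\begin{proof}
The flag $q_b\xi$ has density $\rho_{b+s}$. By a change of variables,
\[
-e_{b+s}=I(\G;q_b\xi)-\E\,\Ent(u\xi\,|\,\G)+\E\log\Jac_h(u\xi).
\]
By \eqref{recover}, the last term is $-\E J(q_b)+O(\log b)$, and $I(\G;q_b\xi)\ge H_b-O(\log b)$. When $s=0$, $\G=h=q_b$ and $u=1$, we also have $I(\G;q_b\xi)\le H_b+O(1)$, because the densities $g_*1$ are comparable for $g$ in one cell. Both claims follow.
\end{proof}

In particular $e_{b+s}\le e_b+e_s+O(\log b)$, so $e_n/n$ converges. Hence so does $H_n/n$, and
\begin{equation}\label{hstar}
h_*:=\lim_{n\to\infty}\frac{H_n}n\le\min\{J_\mu,h_F\}.
\end{equation}
The bound by $h_F$ follows from \eqref{recover}, since $nh_F=I(q_n;q_n\xi)$ when $\xi$ has law $\nu$. Next we turn an entropy bound into a pointwise bound.

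\begin{lemma}\label{bounded}
Let $n\le3s/\Theta$ and $\omega\ge e_n/n+\Theta^{-1/3}$. Then there is a function $F_s$ with $0\le F_s\le\min\{\rho_s,2^{\omega s}\}$ such that $\|\rho_s-F_s\|_1$ is negligible.
\end{lemma}

\begin{proof}
Give a block $w$ of $n$ letters the label $l(w)=\lceil(J(w)-\iota(\D_0(w)))^+\rceil\le Cn$. The elements with given integer parts of the $\log\sigma_i$ meet $O(2^{J})$ cells of $\D_0$, by the formula for Haar measure in Cartan coordinates. So $\E(\iota(\D_0(w))-J(w))^+=O(\log n)$, and $\E\,l(w)\le e_n+O(\log n)$ by Lemma~\ref{chain}. Let $r=\log^2t$ and
\[
T_lf=\E\big[1_{l(w)=l}\;w_*(f1_{\tau(w,\cdot)\le r})\big].
\]
By Lemma~\ref{shadow}, only $2^{O(r)}$ cells contribute to the value of $T_lf$ at a given point. A contributing cell containing $w$ has mass at most $2^{l-J(w)}$, and contributes with density at most $2^{J(w)+O(r)}\|f\|_\infty$. So $T_l$ has norm at most $2^{l+O(r)}$ on $L^\infty$.

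Write $s=Mn+s_0$ with $0\le s_0<n$. Let $F_s$ be the sum of $T_{l_1}\cdots T_{l_M}\rho_{s_0}$ over all labels with $\sum l_i\le(\omega-\frac12\Theta^{-1/3})s$. Then $F_s\le\rho_s$. There are at most $(Cn)^M$ terms and $\rho_{s_0}\le2^{Cn}$, so $F_s\le2^{\omega s}$. The missing mass is negligible by \eqref{transversal} and Hoeffding's inequality.
\end{proof}

\section{Entropy at Polynomial Depth}\label{sec:entropy}

\subsection{Results from \cite{Bre11} and \cite{KPS01}}
Let $F\subset\SL_d(\mathbb K)$ be finite, where $\mathbb K$ is a number field. For a place $v$ of local degree $n_v$, let $\|F\|_v$ be the largest operator norm of an element of $F$, and let $R_v=\lim_n\|F^n\|_v^{1/n}$.

\begin{theorem}[{\cite[Proposition 1.1 and Theorem 1.2]{Bre11}}]\label{heightgap}
There is $C=C(d)$ such that every finite subset of $\SL_d(\overline\Q)$ generating a Zariski dense subgroup has a conjugate $F$ with
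\[
[\mathbb K:\Q]+\sum_vn_v\log\|F\|_v\le C\sum_vn_v\log R_v.
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{KPS01}}]\label{null}
Let $f_1,\dots,f_s\in\Z[x_1,\dots,x_n]$ have degree at most $D$, coefficients bounded by $2^H$, and no common complex zero. Then some positive integer equals $\sum g_if_i$, where the $g_i$ are integer polynomials whose degrees and logarithmic heights are $O_n(D^n(H+\log s+D))$.
\end{theorem}

\subsection{Uniform averaging over conjugates}
A \emph{specialisation} $\pi$ assigns a matrix in $\SL_d(\overline\Q)$ to each atom of $\mu$. We extend it to words in the atoms.

\begin{proposition}\label{powers}
There are $C_1,c_1>0$, an integer $n_0$ and an integer polynomial $P_0$ in the matrix entries, non-zero at the atoms of $\mu$, with the following property. Let $P_0(\pi)\ne0$, and let $w,w'$ be words of length $m\ge1$ such that $x=\pi(w)^{-1}\pi(w')$ is not scalar. Let $\ell\ge C_1m$ be divisible by $n_0$, and let $g$ be the image under $\pi$ of a word of $\ell$ random letters. Then
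\[
\E\sum_\gamma f(\gamma)f(g^{-1}xg\gamma)\le2^{-c_1\ell}
\]
for every unit vector $f\ge0$ in $\ell^2$ of the group generated by $\pi$.
\end{proposition}

\begin{proof}
Let $k_0$ be a large integer, to be fixed in Step 3. The constants in Steps 1 and 2 do not depend on it. We choose $P_0$ to guarantee two things. The first is that $\pi$ generates a Zariski dense subgroup. For this it suffices that its adjoint image spans all endomorphisms and that it violates a law which, by Jordan's theorem, holds in all finite subgroups. The second is that, for $k\le k_0$, words of length $k$ that form a basis of $\End(\wedge^j\R^d)$ still form a basis under $\pi$. Conjugate $\pi$ as in Theorem~\ref{heightgap}, and write $g_n$ for the image of $n$ random letters.

\emph{Step 1: choice of a place.} Put $A_v=\log\|F\|_v$ at finite places and $A_v=1+\log\|F\|_v$ at infinite ones, where $F$ is the image of the atoms. Give the places probabilities proportional to $n_vA_v$. By Theorem~\ref{heightgap}, $\log R_v\ge cA_v$ with probability at least $c$. If $\beta\ne0$ and $\log|\beta|_v\le CkA_v$ for all $v$, then the product formula shows that $\log^-|\beta|_v/A_v$ has mean at most $Ck$.

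Let $\beta_{j,k}$ be the determinant of $\dim\End(\wedge^j\R^d)$ independent copies of $\wedge^jg_k$, viewed as vectors. By (R2) and the choice of $P_0$, it vanishes with probability $O(2^{-\kappa k})$ if $k\le k_0$. Markov's inequality and $\sum k^{-2}<\infty$ now give a place $v$ at which, with $A=A_v>0$,
\begin{itemize}
\item[(a)] $\log R_v\ge cA$;
\item[(b)] $\E[\log^-|\beta_{j,k}|_v\,;\,\beta_{j,k}\ne0]\le Ck^3A$ for all $j$ and all $k\le k_0$;
\item[(c)] each $\wedge^jx^{\pm1}$ is at distance at least $2^{-CmA}$ from the scalars.
\end{itemize}
For (c) we use a non-zero off-diagonal entry or difference of diagonal entries. From now on we work over a finite extension of $\mathbb K_v$ containing the eigenvalues of $x$. Archimedean constants are absorbed in factors $2^{CA}$, since $A\ge1$ there.

Let $\varphi$ be a unit form and $z$ a unit vector for $\wedge^j$. If all the copies of $g_k$ in $\beta_{j,k}$ satisfy $|\varphi(g_kz)|\le2^{-k^4A}$, then $|\beta_{j,k}|\le2^{-(k^4-Ck)A}$. So by (b) there is $\theta=\theta(d)>0$ with
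\begin{equation}\label{mixer}
\P\big(|\varphi(g_kz)|\le2^{-k^4A}\big)\le Ck^{-\theta}\qquad(k\le k_0).
\end{equation}
Hence for fixed $a,a'$ we have $\|ag_ka'\|\ge2^{-k^4A}\|a\|\|a'\|$ outside probability $Ck^{-\theta}$.

\emph{Step 2: linear drift.} Let $Y(n)=\E\log\|g_n\|/A$. Since $\|g_n\|\ge1$, \eqref{mixer} gives
\begin{equation}\label{doubling}
Y(2n+k)\ge(1-Ck^{-\theta})(2Y(n)-k^4).
\end{equation}
Put $k^{(i)}=\lfloor k_*2^{i/8}\rfloor$, with $k_*$ so large that $\sum_{i\ge0}C(k^{(i)})^{-\theta}\le1/2$, and let $B=50k_*^4$. By (a), some word of bounded length has norm at least $2^{dBA}$. When it occurs, the walk has norm at least $2^{BA}$ just before or just after it. So there is a constant $n^{(0)}$ such that, with probability at least $1/2$, this norm is reached by time $n^{(0)}-k_*$. Applying \eqref{mixer} to the $k_*$ letters after the first such time gives $Y(n^{(0)})\ge10k_*^4$. Let $n^{(i+1)}=2n^{(i)}+k^{(i)}$. Then $n^{(i)}\asymp2^i$, and \eqref{doubling} gives $Y(n^{(i)})\ge c_2n^{(i)}$ as long as $k^{(i)}\le k_0$.

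\emph{Step 3: large deviations.} Fix $\eta>0$ small in terms of $c_2$ and $d$. Take $i$ large in terms of $\eta$, and put $n_0=n^{(i)}$ and $k_0=k^{(i)}$. There is $j$ with $\E\log(\sigma_j/\sigma_{j+1})(g_{n_0})\ge c_2n_0A/d$. From now on all matrices act on $V=\wedge^j$, where $\|\wedge^2g\|/\|g\|^2=\sigma_{j+1}/\sigma_j$. Applying \eqref{mixer} to the last $k_0$ letters, we get
\[
\E\log\|g_{n_0}z\|\ge\E\log\|g_{n_0}\|-\eta n_0A
\]
for all unit $z$, and similarly for $\varphi\circ g_{n_0}$. Split $g=g_\ell$ into blocks of length $n_0$. By Azuma's inequality and submultiplicativity, for fixed $\varphi,z$ and outside probability $C2^{-c\ell}$,
\begin{equation}\label{ld}
\|gz\|,\ \|\varphi\circ g\|\ge2^{-3\eta\ell A}\|g\|,\qquad\|\wedge^2g\|\le2^{-c_2\ell A/2d}\|g\|^2.
\end{equation}
By the Cartan decomposition, these bounds imply $|\varphi(gz)|\ge2^{-7\eta\ell A}\|g\|$ for large $\ell$.

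\emph{Step 4: conclusion.} Let $D=\dim V$ and let $t_1,\dots,t_D$ be the eigenvalues of $x$ on $V$. By (c) there are unit forms $\varphi_i$ with $\|(x-t_i)y\|\ge2^{-CmA}|\varphi_i(y)|$ for all $y$. Suppose that $y$ is a unit vector with $\|xy\wedge y\|=r\le1$. Then $\|xy-t'y\|\le r$ for some scalar $t'$. So $|\det(x-t')|\le2^{CmA}r$, and $|t'-t_i|\le2^{CmA}r^{1/D}$ for some $i$. Thus $\min_i|\varphi_i(y)|\le2^{CmA}r^{1/D}$.

Put $u=g^{-1}xg$, fix a unit vector $z$, and take $y$ parallel to $gz$. By Step 3, outside probability $C2^{-c\ell}$,
\[
\|uz\|\ge\|uz\wedge z\|\ge\frac{\|xgz\wedge gz\|}{\|\wedge^2g\|}\ge2^{(c_2/2d-O_d(\eta))\ell A-CmA}>1,
\]
provided that $C_1$ is large. Hence for each $\gamma$ we have $\P(\|u\gamma\|\le\|\gamma\|)\le p:=C2^{-c\ell}$, and the same holds for $u^{-1}$. Split $\E\sum f(\gamma)f(u\gamma)$ according to whether $\|u\gamma\|\le\|\gamma\|$. By Cauchy--Schwarz each part is at most $\sqrt p$.
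\end{proof}

\subsection{The entropy gap}

\begin{proposition}\label{gap}
If $h_\mu>h_*$, then there are $\delta>0$ and $C_*\ge2$ such that, for all large $N$,
\[
H\big(\D_{N^{C_*}}(q_N)\,|\,\D_0(q_N)\big)\ge\delta N.
\]
\end{proposition}

\begin{proof}
Let $\delta_0=h_\mu-h_*$, so that $H(q_m|\D_0(q_m))\ge\delta_0m-o(m)$. Fix a multiple $C_2\ge C_1$ of $n_0$ such that, with $\ell=C_2m$, every atom of $\mu^{*m}$ has mass at least $2^{-c_1\ell}$. Fix $K$ with $|q_\ell|\le Km$. If $H(q_m|\D_{Km}(q_m))\le\delta_0m/2$ for all large $m$, we are done. Otherwise fix a large $m$ for which this fails, and put $n=m+\ell$.

\emph{Choice of $\pi$.} Multiply $P_0$ by finitely many further factors to obtain $P$, non-zero at the atoms, such that $P(\pi)\ne0$ forces $\pi(w)^{-1}\pi(w')$ to be non-scalar whenever the words $w,w'$ of length $m$ represent distinct elements of one cell of $\D_{Km}$. Consider the following polynomials in the matrix entries and one more variable $y$: the polynomials $\det-1$, the polynomial $yP-1$, and the entries of $w-w'$ for all words of length at most $N$ whose values lie in one cell of $\D_{N^{C_*}}$. There are $2^{O(N)}$ of them, with degrees and logarithmic heights $O(N)$. At the atoms of $\mu$, with $y=1/P$, their values are at most $2^{CN-N^{C_*}}$. If $C_*$ is large, Theorem~\ref{null} shows that they have a common zero, which we may take to be algebraic. This gives $\pi$ with $P(\pi)\ne0$. It is well defined on products of at most $N$ letters, and $\pi(q_N)$ is determined by $\D_{N^{C_*}}(q_N)$.

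\emph{The chain rule.} Let $U$ be independent and uniform in the unit ball of $G$. The information that $(\pi(q_N),q_NU)$ carries about the letters is at most $H(\D_{N^{C_*}}(q_N))+O(1)$. We reveal the letters from the left, $n$ at a time. Each of the $\lfloor N/n\rfloor$ steps contributes at least
\[
I\big(w,g\,;\,\pi(wgB),wgBU\big)\ge I(c,g\,;\,wgBU)+I\big(w\,;\,\pi(wgB)\,|\,c,g\big).
\]
Here $w$ and $g$ are blocks of lengths $m$ and $\ell$, $B$ is the product of the remaining letters, and $c=\D_{Km}(w)$. The pair $(c,g)$ determines $\D_0(wg)$ up to $O(1)$ choices. Applying $wgBU$ to a fixed flag and using \eqref{recover}, we see that the first term is at least $H_n-O(\log n)$.

For the second term we use the following bound from \cite{KT17}. If $W$ has law $\theta$, and $O$ has law $p_w$ given $W=w$, then
\begin{equation}\label{bhatt}
I(W;O)\ge-\sum_w\theta(w)\log\sum_{w'}\theta(w')\langle\sqrt{p_w},\sqrt{p_{w'}}\rangle.
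\end{equation}
Indeed, with $p=\sum\theta(w)p_w$ and $S=\sum\theta(w)\sqrt{p_w}$, write $p/p_W$ as the product of $S/\sqrt{p_W}$ and $p/(S\sqrt{p_W})$. The second factor has mean at most $1$, and Jensen's inequality applied to each factor gives \eqref{bhatt}.

We apply \eqref{bhatt} given $c$ and $g$, and average over $g$ inside the logarithm. By Proposition~\ref{powers}, with $f^2$ the law of $\pi(B)$, each inner product with $w'\ne w$ has mean at most $2^{-c_1\ell}\le\theta(w)$. So the second term is at least $H(w|c)-1\ge\delta_0m/2-1$.

As $H_n=h_*n+o(n)$ and $n=O(m)$, each step contributes at least $h_*n+\delta_0m/4$ if $m$ was chosen large enough. Subtracting $H_N=h_*N+o(N)$ completes the proof.
\end{proof}

\section{Decomposition of Random Walks and Information Summation}\label{sec:sum}

The next result collects the deep information of many short blocks in one long block, losing only a constant factor.

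\begin{proposition}\label{summation}
For every $\delta>0$ there are $\kappa_1,K_0>0$ such that the following holds. Let $L\ge K_0m$, $M\ge4L$ and $N\ge K_0M$, and suppose that
\[
H\big(\D_M(q_m)\,|\,\D_{4L}(q_m)\big)\ge\delta m.
\]
Then $q_N$ is $(L,\kappa_1)$-rich outside an event of probability $2^{-\kappa_1L/m}$ plus a negligible quantity.
\end{proposition}

\begin{proof}
Write $q=q_N=h_0\,w_{j_0}g_{j_0}\cdots w_2g_2\,w_1g_1$, where $j_0=\lfloor N/3m\rfloor$, each $w_j$ has $m$ letters and each $g_j$ has $2m$ letters. Let $Q_j$ be the product of the letters after $w_j$. Put $\ell=\lfloor m\min\{\lambda,1\}/2\rfloor$ and $y_k(w)=\iota_w(k\ell,(k+1)\ell)$. Let $\mathcal I$ be the set of integers $i$ with $i_0:=\lceil L/\ell\rceil\le i\le2L/\ell-4$.

For the blocks $w_j$ we may use any shift of the dyadic grids, since this changes the hypothesis by $O(1)$. Averaging over shifts, we can arrange that w.o.p. each $w_j$ is \emph{padded}: for all $k\le t^C$, it is at distance at least $2^{-(k+2)\ell}$ from $\D_{k\ell}(w_j)\setminus\D_{(k+1)\ell}(w_j)$.

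\emph{Step 1: offsets.} Define recursively
\[
\overline Q_j=g_j\overline w_{j-1}g_{j-1}\cdots\overline w_1g_1,\qquad k_j=\lceil|\overline Q_j|/\ell\rceil,
\]
where $\overline w_j$ is a fixed representative of the cell $\D_{(i_0+k_j)\ell}(w_j)$. If each $w_j$ is replaced by $w_jx_j$, then $q$ is multiplied on the right by
\[
(Q_{j_0}^{-1}x_{j_0}Q_{j_0})\cdots(Q_1^{-1}x_1Q_1).
\]
This identity, applied first to the product of the representatives, shows that $|Q_j|=|\overline Q_j|+O(1)$. It then shows, for $i\ge i_0$, that moving each $w_j$ within $\D_{(i+k_j)\ell}(w_j)$ moves $q$ and all $Q_j$ by $O(N2^{-i\ell})$. By (R1) and (R2), w.o.p. $k_1\le C$ and
\begin{equation}\label{offsets}
\lambda m\le(k_{j+1}-k_j)\ell\le Cm\qquad\text{for all }j.
\end{equation}

\emph{Step 2: one window.} We claim that there is a constant $\beta>0$ such that, for $i\in\mathcal I$,
\begin{equation}\label{window}
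\min\Big\{\sum_jy_{i+k_j}(w_j),\ \beta m\Big\}\lesssim\iota_q(i\ell,(i+4)\ell).
\end{equation}
Generate $w_1,w_2,\dots$ in turn as follows, where $k=i+k_j$. First sample the coarse cell $\D_{k\ell}(w_j)$. Then, independently for each subcell in $\D_{(k+1)\ell}$ of positive mass, draw one candidate from $\mu^{*m}$ conditioned on that subcell. Finally sample the subcell, and let $w_j$ be its candidate. Let $\G$ record $h_0$, the $g_j$, the coarse cells and all candidates. The $k_j$ are functions of the $g_j$ and the coarse cells, so the $w_j$ are independent given $\G$.

Let $(w_j')$ be a conditionally independent copy, with product $q'$. Given $\G$ and $(w_j)$, the probability that $w'_j=w_j$ for all $j$ is $2^{-\sum_jy_{i+k_j}(w_j)}$. Otherwise let $j$ be the largest index with $w_j'\ne w_j$. Write $w_j^{-1}w_j'=\exp X$ and $u=g_j^{-1}\exp(X)g_j$, and let $R,R'$ be the two versions of the product after $g_j$. Then $q^{-1}q'=R^{-1}uR'$. So $q$ and $q'$ can lie in one cell of $\D_{(i+4)\ell}$ only if
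\begin{equation}\label{collision}
w_j'\ne w_j\quad\text{and}\quad\dist(R^{-1}uR',1)\le C2^{-(i+4)\ell}.
\end{equation}
This event does not involve the blocks with index larger than $j$.

We bound the probability that \eqref{collision} holds with $w_j$ padded and $g_j$ $\eps$-typical, where $\eps=\ell/8m$. Sum over the possible values of $k=i+k_j$. For each fixed $k$, we may generate the pair $(w_j,w_j')$ at level $k$ independently of $g_j$, and we then condition on $X$, $R$ and $R'$. Only values with
\[
k\ell\le(i+1)\ell+|R|+2(\lambda+\eps)m+O(1)
\]
occur, and $c2^{-(k+2)\ell}\le|X|\le C2^{-L}$. Since $R^{-1}R'$ is bounded, any two solutions $u,u'$ of \eqref{collision} satisfy $|\Ad(R^{-1})\log(u^{-1}u')|\le C2^{-(i+4)\ell}$. Let $\varphi$ be the linear form given by the top singular direction of $\Ad(R^{-1})$. Then
\[
|\varphi(\log(u^{-1}u'))|\le C2^{-(i+4)\ell-|R|}\le C2^{-\ell+2\eps m}|X|2^{2\lambda m}.
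\]
By Lemma~\ref{conjugates} the probability is $O(2^{-cm})$, and it stays exponentially small after summing over $k$ and $j$.

By Markov's inequality, w.o.p. the conditional mass given $\G$ of the cell $\D_{(i+4)\ell}(q)$ is at most $2^{-\sum_jy_{i+k_j}(w_j)}+2^{-\beta m}$. By Step 1, $\D_{i\ell}(q)$ takes at most $t^C$ values given $\G$. Together with \eqref{info} this gives
\[
\iota(\D_{(i+4)\ell}(q)|\G)\lesssim\iota(\D_{(i+4)\ell}(q)|\G,\D_{i\ell}(q))\lesssim\iota_q(i\ell,(i+4)\ell),
\]
which proves \eqref{window}.

\emph{Step 3: summation.} Let $\Sigma$ be the sum over $i\in\mathcal I$ of the left side of \eqref{window}. Then w.o.p. $4\iota_q(L,2L)\ge\Sigma-o(L)$, so it remains to bound $\Sigma$ from below. Put $\overline y_k=\E\min\{y_k(q_m),\beta m/2\}$. As $\sum_ky_k\le Cm$, we have
\[
\sum_k\overline y_k\le Cm,\qquad\sum_{4L-\ell\le k\ell\le M}\overline y_k\ge c\delta m.
\]
Call $i\in\mathcal I$ \emph{open} at step $j$ if $\sum_{j'<j}y_{i+k_{j'}}(w_{j'})\le\beta m/2$, and let
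\[
Z_j=\sum_{i\text{ open at step }j}\min\{y_{i+k_j}(w_j),\beta m/2\}.
\]
Then $0\le Z_j\le Cm$ and $\sum_jZ_j\le\Sigma$. Given $g_j$ and the letters after it, $Z_j$ has mean $\overline Z_j=\sum_{i\text{ open}}\overline y_{i+k_j}$.

Assume \eqref{offsets}. If $K_0$ is large, each $k$ with $4L-\ell\le k\ell\le M$ equals $i+k_j$ for at least $cL/m$ pairs $(i,j)$ with $i\in\mathcal I$. So $\sum_j\sum_{i\in\mathcal I}\overline y_{i+k_j}\ge c\delta L$. At most $2\Sigma/\beta m$ indices $i$ ever cease to be open. Each of them accounts for at most $Cm$ of this sum, because the $k_j$ are distinct. Therefore
\[
\sum_j\overline Z_j\ge c\delta L-C\Sigma.
\]
The partial sums of $(\overline Z_j/2-Z_j)/Cm$ exponentiate to a supermartingale. So $\sum Z_j\ge\frac12\sum\overline Z_j-c\delta L/4$ outside probability $2^{-c'\delta L/m}$. Combining these inequalities gives $\Sigma\ge c''\delta L$.
\end{proof}

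\begin{corollary}\label{constantprob}
For every $\delta>0$ there are $\kappa_0,p_0>0$ with the following property. If $M\ge m$ and $H(\D_M(q_m)|\D_0(q_m))\ge\delta m$, then there are integers $L\asymp m$ and $N=O(M)$ such that $q_N$ is $(L,\kappa_0)$-rich with probability at least $p_0$.
\end{corollary}

\begin{proof}
Let $K$ be a large integer. If half of the entropy lies beyond depth $4Km$, apply Proposition~\ref{summation} with $L=Km$. Otherwise at least $\delta m/4$ lies between depths $cm$ and $4Km$, since $H(\D_{cm}(q_m)|\D_0(q_m))\le d^2cm+O(1)$. Then $\E\,\iota_{q_m}(L,2L)\ge c'm$ for one of boundedly many dyadic $L\asymp m$. As $\iota_{q_m}(L,2L)\le Cm$, we may take $N=m$.
\end{proof}

\section{Smoothing}\label{sec:smooth}

\subsection{A restricted spectral gap}
We use the flattening lemma for $\mathrm{PSL}_d(\R)$, which we identify with $G$ near the identity. Let $P_\eta$ be the normalised indicator of the ball of radius $\eta$, and let $H^{(r)}$ be the $r$-neighbourhood of $H$.

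\begin{lemma}[{\cite[Lemma 4.1]{BISG17}}]\label{flatten}
For all $\alpha,\kappa>0$ there is $\gamma>0$ such that the following holds for small $\eta>0$. Let $\vartheta$ be a symmetric probability measure supported in the unit ball with $\|\vartheta*P_\eta\|_2\ge\eta^{-\alpha}$. Suppose that $\vartheta*\vartheta(H^{(r)})\le\eta^{-\gamma}r^\kappa$ for all $r\ge\eta$ and all proper closed connected subgroups $H$. Then $\|\vartheta*\vartheta*P_\eta\|_2\le\eta^\gamma\|\vartheta*P_\eta\|_2$.
\end{lemma}

Using Sobolev norms on $\F$, let $\mathcal B(K,L)$ be the set of $f$ with
\[
\|f\|_2\le1,\qquad\|f\|_{H^1}\le2^{KL},\qquad\|f\|_{H^{-1}}\le2^{-L/K}.
\]
If $\theta$ is a measure on a cell with representative $\overline w$, and $g\in G$, we write
\[
\theta_g*f=\int(g^{-1}\overline w^{-1}wg)_*f\,d\theta(w).
\]

\begin{proposition}\label{restricted}
For every $K\ge1$ there is $\eps>0$, with $1/\eps$ an integer, such that the following holds for large $L$. Let $D\in[L,2L]$, and let $g$ be a block of $2n$ letters, where $n=\lfloor(D-\eps L)/2\lambda\rfloor$. Let $\theta$ be a measure of mass at most $1$ on a cell of $\D_D$, giving mass at most $2^{-E}$ to each cell of $\D_{D+\eps L}$. Then for all $f\in\mathcal B(K,L)$,
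\[
\E\big[\|\theta_g*f\|_2^2\,;\ g\text{ is $\eps^2$-typical}\big]\le C(2^{-E}+2^{-\eps L}).
\]
\end{proposition}

\begin{proof}
Let $\U(y)f=(f\circ y^{-1})\Jac_{y^{-1}}^{1/2}$ be the unitary representation on $L^2(\F)$. For typical $g$, the elements $u=g^{-1}\overline w^{-1}wg$ are within $2^{-\eps L/2}$ of the identity, so $\|u_*f-\U(u)f\|_2\le C2^{-\eps L/2}$. Replace $u_*$ by $\U(u)$ and expand the square. The pairs with $\dist(w,w')\le2^{-D-\eps L}$ contribute $O(2^{-E})$. For any other pair write $w^{-1}w'=\exp X$, and let $\sigma$ be the law of $g^{-1}\exp(X)g$ given that $g$ is typical. It suffices to prove
\begin{equation}\label{sigmagap}
\|\U(\sigma)f\|_2\le2^{-\eps L}.
\end{equation}

\emph{Flattening.} Let $H$ be a proper closed connected subgroup, which we may assume non-trivial, with Lie algebra $\mathfrak h$. By simplicity of $\g$ and compactness of the Grassmannians, there are a unit vector $Y\in\mathfrak h$ and a unit form $\psi$ vanishing on $\mathfrak h$ such that $\varphi=\psi([\,\cdot\,,Y])$ has norm at least $c$. Let $y$ lie in the unit ball, and let $u,u'$ be near the identity with $yu,yu'\in H^{(r)}$. Then $\Ad(u^{-1}u')$ preserves $\mathfrak h$ up to $O(r)$. So does its logarithm, and hence $|\varphi(\log(u^{-1}u'))|\le Cr$.

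Put $\eta=2^{-2KL}$. Since $|X|2^{2\lambda n}\ge c2^{-2\eps L}$, Lemma~\ref{conjugates} gives, for $r\ge\eta$,
\[
\sigma(y^{-1}H^{(r)})\le C(2^{3\eps L}r)^\kappa+C2^{-\kappa n}\le\eta^{-2\eps}r^{\kappa'},
\]
where $\kappa'>0$ depends on $K$ but not on $\eps$. Let $\check\sigma$ be the image of $\sigma$ under inversion. The same bound for the mass of $H^{(r)}$ follows for every bounded convolution power of $\check\sigma*\sigma$. Let $\alpha>0$ be small in terms of $K$, take $\gamma$ from Lemma~\ref{flatten}, and assume $2\eps\le\gamma$. Then for some $j\le d^2/\gamma+1$, the measure $\vartheta=(\check\sigma*\sigma)^{*2^j}$ satisfies $\|\vartheta*P_\eta\|_2\le\eta^{-\alpha}$.

\emph{Mixing.} Let $\phi\ge0$ be a smooth compactly supported function equal to $1$ on the unit ball of $G$. Then $\int\phi(y)|\langle\U(y^{-1})f,f\rangle|^2dy\le\|\mathcal K\|_{L^2(\F\times\F)}$, where
\[
\mathcal K(\xi,\xi')=\int\phi(y)f(y\xi)\overline{f(y\xi')}\big(\Jac_y(\xi)\Jac_y(\xi')\big)^{1/2}dy.
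\]
By Cauchy--Schwarz, $|\mathcal K|\le C$. Outside a set of measure $O(r^c)$, the pair $(\xi,\xi')$ is the image of a fixed pair of opposite flags under an element of norm at most $1/r$. For such a pair, the submersion $y\mapsto(y\xi,y\xi')$ takes the smooth weight in the integral to a density of $C^1$-norm $O(r^{-C})$. So $|\mathcal K(\xi,\xi')|\le Cr^{-C}\|f\|_{H^{-1}}$. Optimising $r$ gives $\|\mathcal K\|_2\le2^{-2cL/K}$.

Finally $\|\U(P_\eta)f-f\|_2\le C\eta\|f\|_{H^1}$. By the spectral theorem and Cauchy--Schwarz,
\[
\|\U(\sigma)f\|_2^{2^{j+1}}\le\langle\U(\vartheta)f,f\rangle\le C\eta^{-\alpha}2^{-cL/K}+C2^{-KL}\le2^{-cL/2K}.
\]
The bound on $j$ does not depend on $\eps$, so \eqref{sigmagap} holds if $\eps$ is small enough.
\end{proof}

We apply this after a frequency decomposition. Let $S_a$ be the heat operator on $\F$ at time $4^{-a}$, and put $\Pi_s=S_{C_3s}-S_{s/C_3}$ for a large constant $C_3$. The function $\rho_s$ is $2^{Cs}$-Lipschitz, so $S_{C_3s}$ changes it by an exponentially small amount. By (R3), $\|S_{s/C_3}(\rho_s-\rho_{s'})\|_1$ is exponentially small for $s'\ge\lfloor s/2\rfloor$. Hence, if $n\le s/\Theta$ and the $F_s$ are given by Lemma~\ref{bounded}, then up to negligible errors in $L^1$,
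\begin{align}
\rho_s&=\Pi_sF_s+S_{s/C_3}F_{\lfloor s/2\rfloor},\label{dec1}\\
\rho_{s+1}-\rho_s&=\Pi_s(F_{s+1}-F_s).\label{dec2}
\end{align}
Note that $\|F_s\|_2^2\le2^{\omega s}$. Also, if $L\le s\le KL$, then $\Pi_s$ maps the unit ball of $L^2$ into a bounded multiple of $\mathcal B(C_3K,L)$. Put $C_0=\lceil1+2/\lambda\rceil$.

\subsection{Contracting the entropy deficit}

\begin{proposition}\label{contract}
For all $\kappa_0,p_0\in(0,1)$ there is $c_3>0$ such that the following holds. Suppose that $q_N$ is $(L,\kappa_0)$-rich with probability at least $p_0$, and that $n\le L/\Theta$. Then $n'=\lceil(N+L)\Theta\rceil$ satisfies
\[
\frac{e_{n'}}{n'}\le(1-c_3)\frac{e_n}n+O(\Theta^{-1/3}).
\]
\end{proposition}

\begin{proof}
Let $s=L$ and $\omega=e_n/n+\Theta^{-1/3}$, and take $\eps$ from Proposition~\ref{restricted} with $K=C_3$. Dividing $[L,2L]$ into $1/\eps$ intervals, we find $D$ such that a block $w$ of $N$ letters satisfies
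\begin{equation}\label{success}
\iota_w(D,D+\eps L)\ge\kappa_0\eps L
\end{equation}
with probability at least $\eps p_0$. For $b\ge N+C_0L$ write $q_b=h_0wg$, with $g$ as in Proposition~\ref{restricted}. Let $\G$ record $h_0$, $\D_D(w)$ and $g$, and put $h=h_0\overline wg$ and $u=g^{-1}\overline w^{-1}wg$. On the negligible event that $g$ is not typical, we instead let $\G$ record $w$ too, and put $h=q_b$ and $u=1$. We estimate the middle term of \eqref{increment}.

For each fixed $u$ we have $\Ent(u_*\rho_s)\le e_s+O(1)\le\omega s+O(1)$, by Lemma~\ref{bounded}. Now consider a cell of $\D_D$ in which \eqref{success} has conditional probability at least $\eps p_0/2$. Such cells carry at least $\eps p_0/2$ of the probability of \eqref{success}. Let $\theta$ be the law of $w$ given the cell and \eqref{success}. It satisfies the hypothesis of Proposition~\ref{restricted} with $E=\kappa_0\eps L-O(1)$. By \eqref{dec1}, $\theta_g*\rho_s=f_1+f_2$, where $\|f_2\|_1$ is negligible and, averaging over typical $g$,
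\[
\E\|f_1\|_2^2\le C2^{(\omega-\kappa_0\eps)s}+C2^{\omega s/2}\le C2^{(1-c)\omega s}.
\]
The last step uses $\omega\le C$. As $\theta_g*\rho_s\le2^{Cs}$, Jensen's inequality on the set $\{|f_2|\le|f_1|\}$ gives $\Ent(\theta_g*\rho_s)\le\log(1+\|f_1\|_2^2)+O(1)$. The mean of this is at most $(1-c)\omega s+O(1)$.

By convexity of $\Ent$, we obtain $\E\,\Ent(u\xi|\G)\le(1-c_3)\omega s+O(1)$. So \eqref{increment} gives
\[
e_{b+L}\le e_b+(1-c_3)\omega L+O(\log t).
\]
Sum this from some $b=O(N+L)$ up to $n'$.
\end{proof}

\subsection{Removing the oscillation}

\begin{proposition}\label{kill}
For every $K\ge C_0$ there is $c_K>0$ such that the following holds. Let $\kappa\in(0,1]$, and suppose that $e_n/n+\Theta^{-1/3}\le c_K\kappa$ for some $n\le L/\Theta$. Let $C_0L\le s\le KL$ and $N\le b$. Let $\mathcal E$ be an event, determined by the first $b$ let\-ters, on which $\gamma_{b-N+1}\cdots\gamma_b$ is $(L,\kappa)$-rich. Then
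\[
\big\|\E\big[1_{\mathcal E}\,(q_b)_*(\rho_{s+1}-\rho_s)\big]\big\|_1
\]
is negligible.
\end{proposition}

\begin{proof}
Take $\eps$ from Proposition~\ref{restricted} with $C_3K$ in place of $K$, and write $q_b=h_0w$, where $w$ has $N$ letters. Splitting $\mathcal E$ into $1/\eps$ parts, we may assume that $\iota_w(D,D+\eps L)\ge\kappa\eps L$ on $\mathcal E$ for a fixed $D$. Condition on the first $b-N$ letters and on $\D_D(w)$, and let $\theta$ be the conditional law of $w$ restricted to $\mathcal E$. It gives mass at most $2^{-\kappa\eps L}$ to each cell of $\D_{D+\eps L}$.

With $g$ as in Proposition~\ref{restricted}, we have $\rho_{s+1}-\rho_s=\E\,g_*(\rho_{s'+1}-\rho_{s'})$ for some $s'\in[L,KL]$. Pushing forward by $h_0\overline wg$ preserves $L^1$-norms. So it suffices to bound $\E\|\theta_g*(\rho_{s'+1}-\rho_{s'})\|_1$. Atypical $g$ contribute negligibly. By \eqref{dec2} and Proposition~\ref{restricted}, the rest is at most
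\[
C2^{c_K\kappa KL/2}\,2^{-\kappa\eps L/2}
\]
plus a negligible quantity. Take $c_K=\eps/2K$, and note that $\kappa\ge\Theta^{-1/3}$.
\end{proof}

\section{Proof of Theorem~\ref{main} and Theorem~\ref{dichotomy}}\label{sec:end}

By \eqref{hstar}, the hypothesis of either theorem implies $h_\mu>h_*$. Both theorems therefore follow from the next proposition. Indeed, it shows that $\rho_n$ converges in $L^1$ to a density $\rho$ of $\nu$, with $\|\rho-\rho_n\|_1=O_A(n^{-A})$. Since $\rho_n\le2^{Cn}$, we get $\nu(\rho>2^{Cn+1})=O_A(n^{-A})$, which gives the integrability.

\begin{proposition}\label{decay}
If $h_\mu>h_*$, then $\|\rho_{t+1}-\rho_t\|_1=O_A(t^{-A})$ for every $A$.
\end{proposition}

\begin{proof}
Let $\delta$ and $C_*$ be as in Proposition~\ref{gap}. We first note that
\begin{equation}\label{flat}
\lim_{n\to\infty}e_n/n=0.
\end{equation}
To see this, take $t=m$ large and $n=\lfloor\sqrt m\rfloor$. Corollary~\ref{constantprob} with $M=m^{C_*}$ and Proposition~\ref{contract} show that the limit is at most $1-c_3$ times itself.

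Now let $t$ be large, and fix $K\ge C_0$ and $\kappa$. A \emph{trial} is a triple $(b,N,L)$ with $N\le b$ and $C_0L\le t-b\le KL$. It \emph{succeeds} if $\gamma_{b-N+1}\cdots\gamma_b$ is $(L,\kappa)$-rich. Take a list of at most $t$ trials, ordered by $b$, for which the hypothesis on $e_n$ in Proposition~\ref{kill} holds. Split $\rho_{t+1}-\rho_t=\E\,(q_t)_*(\rho_1-\rho_0)$ according to the first successful trial. Proposition~\ref{kill} gives
\begin{equation}\label{trials}
\|\rho_{t+1}-\rho_t\|_1\le2\,\P(\text{no trial succeeds})+O_A(t^{-A}).
\end{equation}
Put $T=t^{1/(2C_*)}$ and $\Lambda=\lceil\log^2t\rceil$. We distinguish two cases.

\emph{Case 1: some integer $m\in[T^{1/4},T]$ satisfies}
\[
H\big(\D_{m^{C_*}}(q_m)\,|\,\D_{4m\Lambda}(q_m)\big)\ge\delta m/2.
\]
Let $L=m\Lambda$ and $N=\lceil K_0m^{C_*}\rceil=O(t^{1/2})$. By Proposition~\ref{summation}, $q_N$ is $(L,\kappa_1)$-rich w.o.p. Take $K=C_0$, $\kappa=\kappa_1$ and the single trial $(t-C_0L,N,L)$. By \eqref{flat}, the hypothesis on $e_n$ holds with $n=\lfloor\sqrt L\rfloor$. So \eqref{trials} finishes this case.

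\emph{Case 2: there is no such $m$.} Then
\begin{equation}\label{shallow}
H\big(\D_{4m\Lambda}(q_m)\,|\,\D_0(q_m)\big)\ge\delta m/2\qquad\text{for all }m\in[T^{1/4},T].
\end{equation}
We first make \eqref{flat} quantitative. Given $n\in[T^{1/4},T^{1/2}]$, apply Corollary~\ref{constantprob} with $m=\lceil Cn\Theta\rceil$ and $M=4m\Lambda$. Proposition~\ref{contract} then gives $n'\in[n,n\Theta^3]$ with $e_{n'}/n'\le(1-c_3)e_n/n+O(\Theta^{-1/3})$. Starting from $\lceil T^{1/4}\rceil$ and iterating $\lfloor c\log t/\log\log t\rfloor$ times, we find $n\in[T^{1/4},T^{1/2}]$ with
\[
e_n/n=O(\Theta^{-1/3})=O(\log^{-10}t).
\]
So for any fixed $K$ and large $t$, Proposition~\ref{kill} applies with $\kappa=\log^{-3}t$ to all $L\ge cT^{2/3}$.

Let $m$ range over the powers of $2$ in $[T^{2/3},T]$, and $L$ over the powers of $2$ in $[cm,4m\Lambda]$. Let $p(m,L)$ be the probability that $q_m$ is $(L,\kappa)$-rich, and set it to zero for other pairs. By \eqref{shallow}, $\sum_L\iota_{q_m}(L,2L)$ has mean at least $\delta m/4$. This sum is at most $Cm$, and the values of $L$ for which $q_m$ is not rich contribute at most $8\kappa m\Lambda=o(m)$. Hence
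\begin{equation}\label{hit}
\sum_Lp(m,L)\ge c\qquad\text{for every }m.
\end{equation}

Let $K$ be large. For each $L$, choose an admissible $m=m(L)$ maximising $(L/m)p(m,L)$. Among the letters with indices in $(t-KL,t-KL/2]$, choose at least $KL/4m$ disjoint blocks of length $m$, and use each as a trial with parameter $L$. These ranges of indices are disjoint for different $L$, so all the trials are independent. As $m$ runs over powers of $2$ with $m\le CL$, we have $\sum_mm/L\le C$, and therefore
\[
\max_m\frac Lm\,p(m,L)\ge c\sum_mp(m,L).
\]
There are at least $c\log t$ values of $m$. So by \eqref{hit},
\[
\P(\text{no trial succeeds})\le\exp\Big(-cK\sum_m\sum_Lp(m,L)\Big)\le t^{-c'K},
\]
where $c'$ does not depend on $K$. Since $K$ is arbitrary, \eqref{trials} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classification}]
One direction is Theorem~\ref{main}. Conversely, suppose that $\nu$ has a density $\rho$. The measure $\nu$ is $\Gamma$-quasi-invariant, with bounded Radon--Nikodym derivatives. As $\Gamma$ acts ergodically on $(\F,\vol)$, it is equivalent to $\vol$. For $\xi$ with law $\nu$ we have
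\[
\log\frac{d\gamma_1\nu}{d\nu}(\gamma_1\xi)=-\log\Jac_{\gamma_1}(\xi)+\log\rho(\xi)-\log\rho(\gamma_1\xi).
\]
The last two terms have the same law and a bounded difference, so their difference has mean zero. Furstenberg's formula then gives $h_F=J_\mu$, and so $h_\mu\ge J_\mu$. If equality held, $(\F,\vol)$ would be the Poisson boundary, and $\Gamma$ would act amenably on it \cite{Zim78}. It would then act amenably on the extension $G\to\F$. This is impossible for a dense subgroup of a connected non-solvable Lie group \cite{Zim87}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nearrotations}]
By the uniform Tits alternative \cite{Bre08}, two words of length bounded in terms of $d$, in the atoms and their inverses, generate a free group. So $\mu'=(\delta_1+\mu)/2$ has norm at most $1-c$ on $\ell^2(\Gamma)$, with $c=c(d,p)>0$. Hence $h_\mu\ge h_{\mu'}\ge-2\log(1-c)$. On the other hand $J_\mu\le d^2\log(1+\eps)$, so Theorem~\ref{main} applies when $\eps$ is small.
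\end{proof}

\end{document}
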